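\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\new}{\mathrm{new}}

\title{The irreducible decomposition of $L^2(\Hom(F_n,K))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
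\maketitle

\begin{abstract}
For a compact Lie group $K$, the automorphism group of the free group $F_n$ acts unitarily on $L^2(\Hom(F_n,K))$. We decompose this representation into irreducibles when $K$ is connected and simple and $n\geq3$, which solves the free group form of a problem of Goldman for these groups. On the character variety there are only finitely many summands, and for $K=\SU(2)$ there are three. For semisimple $K$ we obtain an irreducibility theorem that applies to the Torelli subgroup of $\Aut(F_n)$, and to every term of its Johnson filtration. We also show that every non-trivial normal subgroup of $\Out(F_n)$ acts ergodically on the character variety. The proofs describe the operators commuting with the stabiliser of a partial basis of $F_n$, then compare these descriptions for different partial bases.
\end{abstract}

\section{Introduction}
Fix a basis $x_1,\dots,x_n$ of the free group $F_n$, and let $K$ be a compact connected Lie group. Evaluation on the basis identifies $\Hom(F_n,K)$ with $K^n$. The group $\Aut(F_n)$ acts on this space by precomposition and preserves Haar measure, so it acts unitarily on $L^2(K^n)$. The conjugation-invariant functions make up $L^2(K^n/K)$, the $L^2$-space of the \emph{character variety}, and there the action factors through $\Out(F_n)$. For $n\geq3$, Goldman \cite{Goldman07} proved ergodicity when $K=\SU(2)$, and Gelander \cite{Gelander} proved it for every $K$. Fisher \cite{Fisher} applied ergodicity to the spectral gap conjecture for $\SU(2)$. Recently, Cantat--Dupont--Martin-Baillon \cite{CDM} described the invariant measures when $n$ is large compared with $K$; see also \cite{Nielsen}.

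Ergodicity says that the trivial representation occurs once in $L^2(K^n)$. In this paper, we find all of the remaining constituents. To our knowledge, this had not been done for any non-abelian $K$.

Suppose that $K$ is \emph{simple}, by which we mean that its Lie algebra is. Let $L^2_{\new}(K^n)$ be the orthogonal complement of the functions pulled back from $(K/C)^n$, where $C$ runs over the non-trivial closed normal subgroups of $K$, including $K$ itself. The compact group $\Aut(K)$ acts on this space by postcomposition. Each irreducible representation $U$ of $\Aut(K)$ therefore gives a unitary representation
\[ \cH(K,U):=\big(L^2_{\new}(K^n)\otimes U\big)^{\Aut(K)} \]
of $\Aut(F_n)$.

\begin{maintheorem}\label{A}
Let $n\geq3$, and let $K$ be a compact connected simple Lie group. The representations $\cH(K,U)$ are irreducible and infinite-dimensional, and
\[ L^2(K^n)\;\cong\;\C\;\oplus\bigoplus_{C\leq Z(K)}\ \bigoplus_{U}\ \cH(K/C,U)^{\oplus\dim U}, \]
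where $U$ runs over the irreducible representations of $\Aut(K/C)$. Moreover, $\cH(K,U)\cong\cH(K',U')$ if and only if some isomorphism $K\to K'$ carries $U$ to $U'$.
\end{maintheorem}

The conjugation-invariant functions correspond to those $U$ that factor through the finite group $\Out(K/C)$. This gives the following.

\begin{corollary}\label{charvar}
For $n\geq3$ and $K$ simple, $L^2(K^n/K)$ is a finite sum of irreducible representations of $\Out(F_n)$. There are three summands for $K=\SU(2)$. For $K=\SU(m)$ with $m\geq3$ there are $2d(m)+1$, where $d(m)$ is the number of divisors of $m$.
\end{corollary}

The hypothesis $n\geq 3$ is needed. When $n=2$, the conjugacy class of the image of $[x_1,x_2]$ is invariant up to inversion, so the action is not even ergodic.

We deduce Theorem~\ref{A} from a statement about much smaller groups of automorphisms. Let $A_i$ be the free factor generated by the $x_j$ with $j\neq i$. For $u,v\in A_i$, let $T_i(u,v)$ be the automorphism that fixes $A_i$ pointwise and takes $x_i$ to $u^{-1}x_iv$. We call $\Gamma\leq\Aut(F_n)$ \emph{thick} if, for each $i$, it contains $T_i(\Lambda_i\times\Lambda_i)$ for some non-trivial normal subgroup $\Lambda_i$ of $A_i$. For $n\geq3$, subgroups of finite index are thick. So are the Torelli subgroup $\IA_n$, the terms of its Johnson filtration, and the terms of its derived series.

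Now let $K=K_1\times\dots\times K_r$ be a product of simply-connected compact simple Lie groups, with centre $Z$. The compact group
\[ G:=\Hom(F_n,Z)\rtimes\Aut(K) \]
acts on $\Hom(F_n,K)$ by $(z,\alpha)\rho=z\cdot(\alpha\circ\rho)$. Write $L^2_0$ for the functions of mean zero, and put
\[ H^0:=L^2_0(K_1^n)\otimes\dots\otimes L^2_0(K_r^n),\qquad H^0_V:=(H^0\otimes V)^G, \]
for each finite-dimensional unitary representation $V$ of $G$.

\begin{maintheorem}\label{B}
Let $n\geq3$, and let $\Gamma$ be a thick subgroup of $\Aut(F_n)$ acting trivially on $\Hom(F_n,Z)$. Every bounded $\Gamma$-equivariant operator $H^0_V\to H^0_W$ is induced by a $G$-equivariant linear map $V\to W$. In particular, the spaces $H^0_V$ with $V$ irreducible are irreducible, pairwise inequivalent representations of $\Gamma$.
\end{maintheorem}

The space $L^2(K^n)$ is the sum of the spaces $H^0$ attached to the subproducts of $K$, so Theorem~\ref{B} decomposes it into irreducible representations of $\Gamma$. If all the $K_k$ are equal, then $G$ surjects onto the symmetric group $S_r$. Taking $V$ to be an irreducible representation of $S_r$, we obtain a form of Schur--Weyl duality.

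\begin{corollary}
Let $n\geq3$, let $K$ be simple with trivial centre, and let $\cH$ be the space of $\Aut(K)$-invariant functions in $L^2_0(K^n)$. Every Schur functor of $\cH$, and in particular every symmetric and exterior power, is irreducible under $\IA_n$.
\end{corollary}

A normal subgroup of $\Aut(F_n)$ is not required to contain any of the $T_i(u,v)$. Our last theorem treats all normal subgroups.

\begin{maintheorem}\label{C}
Let $n\geq3$, and let $N$ be a normal subgroup of $\Aut(F_n)$ that is not contained in $\Inn(F_n)$.
\begin{enumerate}
\item The group $N$ acts ergodically on $\Hom(F_n,K)$, for every compact connected semisimple Lie group $K$.
\item If $n\geq4$ and $K$ is simple with trivial centre, then $N$ acts irreducibly on the $\Aut(K)$-invariant functions in $L^2_0(K^n)$.
\end{enumerate}
\end{maintheorem}

We do not know whether part (2) holds for $n=3$, or for the other representations $\cH(K,U)$ of a centreless $K$.

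\textbf{A comparison with surface groups.} The mapping class group of a closed oriented surface acts on the character variety of its fundamental group. For compact $K$, this action is ergodic on each component, by work of Goldman \cite{Goldman97} and Pickrell--Xia \cite{PX}. Goldman \cite[Section 2]{Goldman06} posed the problem of decomposing the resulting unitary representation into irreducibles. Theorem~\ref{A} and Corollary~\ref{charvar} answer the same question for free groups. Our argument does not apply to surfaces, since it uses non-abelian free groups of automorphisms that alter just one generator.

Part (1) of Theorem~\ref{C} also has predecessors for surfaces. Funar--March\'e \cite{FM} proved ergodicity of the Johnson kernel for $K=\SU(2)$, and Bouilly \cite{Bouilly} proved ergodicity of the Torelli group for semisimple $K$. March\'e--Wolff \cite{MW} showed, for $K=\SU(2)$, that almost every orbit of a non-central normal subgroup is dense. As they do, we work with commutators of a member of the normal subgroup with a twist.

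\textbf{Approach of the paper.} The automorphisms $T_i(u,v)$ fix the partial basis $\{x_j\mid j\neq i\}$. On almost every fibre of $K^n\to K^{n-1}$, they act by a dense group of left and right translations. This observation underlies the proof of ergodicity in \cite{Gelander}. We expand functions on the fibres by the Peter--Weyl theorem, and show that the finite-dimensional representations which appear remember the point of $K^{n-1}$ over which they lie, up to symmetry. An intertwining operator is thus a Fourier multiplier in the variable $x_i$, with symbol depending on the other variables. Being such a multiplier in each of at least three variables forces the symbol to be constant.

\textbf{Conventions.} Throughout, $n\geq3$. Hilbert spaces are complex, operators are bounded, and compact groups carry their Haar probability measures. For $\gamma\in\Aut(F_n)$, we write $(\pi(\gamma)f)(\rho)=f(\rho\circ\gamma)$. We use the basic structure and representation theory of compact Lie groups as found in \cite{Bourbaki}.

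\textbf{Outline of the paper.} Section 2 fixes notation and gives a criterion for a subgroup of $K$ to be dense. In Section 3, we state two theorems about the $T_i(u,v)$ and derive Theorems~\ref{A} and~\ref{B} from them. These two theorems are proved in Section 4. Section 5 contains the proof of Theorem~\ref{C}.

\section{The space of representations}
From now on, $K=K_1\times\dots\times K_r$ is simply-connected, $Z$ and $G$ are as above, and $X=\Hom(F_n,K)$. For a finite-dimensional unitary representation $V$ of $G$, let $H_V$ be the space of $G$-equivariant members of $L^2(X;V)$. Let $P_i^k$ be the projection that averages a function over the $K_k$-component of $\rho(x_i)$. These projections commute, and $H^0_V$ consists of those $f\in H_V$ with $P_1^k\cdots P_n^kf=0$ for every $k$.

\textbf{Fourier components.} Given $i$, we write $\rho\in X$ as $(y,s)$, where $y\in Y_i:=\Hom(A_i,K)$ is the restriction of $\rho$, and $s=\rho(x_i)$. Then
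\begin{equation}\label{twist}
\big(\pi(T_i(u,v))f\big)(y,s)=f\big(y,\;y(u)^{-1}s\,y(v)\big).
\end{equation}
We abbreviate $T_i(1,w)$ to $R_i(w)$.

For an irreducible representation $\sigma$ of $K$, let $\cE_\sigma\subset L^2(K)$ be its space of matrix coefficients, $\chi_\sigma$ its character, and $\omega_\sigma$ its central character. Expanding in the variable $s$ gives $f=\sum_\sigma f_{i,\sigma}$, with $f_{i,\sigma}(y,\cdot)\in\cE_\sigma\otimes V$. Let $Z_i$ be the $i$th factor of $\Hom(F_n,Z)=Z^n$. If $f\in H_V$, then $f_{i,\sigma}$ takes values in
\[ V_{i,\sigma}:=\{v\in V\mid Z_i\text{ acts on }v\text{ by }\omega_\sigma\}. \]

We call $\sigma$ \emph{full} if it is non-trivial on every $K_k$, or equivalently if its kernel is finite. We call $f$ \emph{$i$-full} if $f_{i,\sigma}=0$ whenever $\sigma$ is not full. The projection onto the $i$-full functions is $\prod_k(1-P_i^k)$. It commutes with $G$, and the $i$-full members of $H_V$ lie in $H^0_V$.

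\textbf{Dense subgroups.} For an element $c$ of a compact simple Lie group, put $t(c)=\tr\Ad(c)$. This function is analytic and non-constant, so each of its level sets is null.

\begin{lemma}\label{dense}
Let $A$ be a free group of finite rank at least two, and let $\Lambda$ be a non-trivial normal subgroup. Write $y=(y_1,\dots,y_r)$ for a homomorphism $A\to K$.
\begin{enumerate}
\item Suppose that each $y_k(\Lambda)$ is dense in $K_k$, and that the numbers $t(y_k(a))$ are distinct for some $a\in A$. Then $y(\Lambda)$ is dense in $K$.
\item For almost every $y$, the group $y(\Lambda)$ is dense in $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The Lie algebra of the closure of $y(\Lambda)$ surjects onto each simple factor $\mathfrak k_k$, and is normalised by $y(A)$. If it is proper, then by Goursat's lemma its image in some $\mathfrak k_k\oplus\mathfrak k_l$ is the graph of an isomorphism. That isomorphism conjugates $\Ad y_k(a)$ to $\Ad y_l(a)$, contrary to hypothesis.

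(2) By part (1), we may assume that $K$ is simple. It is classical that almost every pair of elements generates a dense subgroup of $K$ (see \cite{Gelander}). Hence the closure of $y(\Lambda)$ is normal in $K$ for almost every $y$. Choose $1\neq w\in\Lambda$. As $K$ has free subgroups of every finite rank, the condition $y(w)\in Z$ defines a proper analytic subset, which is null. A closed normal subgroup of $K$ that is not central equals $K$.
\end{proof}

We combine this lemma with a theorem of Kawada--It\^o \cite{KI}, in the following form. Let $m$ be a probability measure of full support on a countable group $\Lambda$, and let $\theta$ be a homomorphism from $\Lambda$ to a compact connected Lie group $L$, with dense image. Then for each continuous function $h$ on $L$,
\begin{equation}\label{equi}
\lim_{p\to\infty}\ \sum_{w\in\Lambda}m^{*p}(w)\,h(\theta(w))=\int_Lh.
\end{equation}

\section{Intertwining operators}
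Fix non-trivial normal subgroups $\Lambda_i$ of the $A_i$. Passing to commutator subgroups, we assume that $\Lambda_i\leq[A_i,A_i]$. The groups $T_i(\Lambda_i\times\Lambda_i)$ then generate a subgroup $\Gamma_0$ of $\IA_n$, which commutes with $G$. Every thick group contains a group $\Gamma_0$ of this form. The proofs of the next two theorems are deferred to Section 4.

\begin{theorem}\label{multiplier}
Let $S\colon H_V\to H_W$ commute with $T_i(\Lambda_i\times\Lambda_i)$. There are measurable maps $\Phi_{i,\sigma}\colon Y_i\to\Hom(V_{i,\sigma},W)$, one for each full $\sigma$, such that every $i$-full $f\in H_V$ satisfies
\[ (Sf)(y,s)=\sum_\sigma\Phi_{i,\sigma}(y)\,f_{i,\sigma}(y,s). \]
If instead $H_W$ is formed from a simply-connected group $K'\not\cong K$ with $\dim K'\leq\dim K$, then any such $S$ vanishes on the $i$-full functions.
\end{theorem}

\begin{theorem}\label{spread}
For $f\in H^0_V$ and $\epsilon>0$, there is $\gamma\in\Gamma_0$ such that $\pi(\gamma)f$ is within $\epsilon$ of a $1$-full member of $H_V$. Consequently, a $\Gamma_0$-equivariant operator on $H^0_V$ that vanishes on the $1$-full functions is zero.
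\end{theorem}

We shall also see, in \eqref{model} below, that the $i$-full members of $H_V$ form an infinite-dimensional space when $V\neq0$, and that they do not all take values in one proper subspace of $V$.

\textbf{Comparing two multipliers.} A maximal torus $T$ of $K$ acts on $V$ through $\Inn(K)\leq G$, with weights in the root lattice. It also acts on each $\cE_\tau$ by conjugation, and here the weights are the differences of weights of $\tau$. We say that $\tau$ is \emph{large} if it is full and each weight of $V$ occurs in $\cE_\tau$. Any $\tau$ whose highest weight is far enough from the walls is large, so there are large representations with every central character.

\begin{lemma}\label{compare}
Let $S\colon H_V\to H_W$ commute with $\Gamma_0$. Let $i\neq j$, let $\sigma$ be full, and let $\tau$ be large. For almost every $\rho\in X$, the maps $\Phi_{i,\sigma}(\rho|_{A_i})$ and $\Phi_{j,\tau}(\rho|_{A_j})$ agree on $V_{i,\sigma}\cap V_{j,\tau}$.
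\end{lemma}
\begin{proof}
Write $\rho=(s_i,s_j,q)$, where $q\in K^{n-2}$ lists the images $s_l$ of the other generators. Let $E$ be the sum of the spaces $\cE_{\sigma'}\otimes\cE_{\tau'}\otimes V$, over all $(\sigma',\tau')$ in the finite $\Aut(K)$-orbit of $(\sigma,\tau)$. We regard $E$ as a $G$-module of $V$-valued functions of $(s_i,s_j)$. A continuous $G$-equivariant map $K^{n-2}\to E$ defines a function $f\in H_V$ that is both $i$-full and $j$-full. Computing $Sf$ twice with Theorem~\ref{multiplier}, we have
\begin{equation}\label{twoways}
\sum_{\sigma'}\Phi_{i,\sigma'}(\rho|_{A_i})\,f_{i,\sigma'}(\rho)=\sum_{\tau'}\Phi_{j,\tau'}(\rho|_{A_j})\,f_{j,\tau'}(\rho)
\end{equation}
for almost every $\rho$. These maps $f$ form a separable Banach space, and for fixed $\rho$ both sides are continuous in $f$. We may therefore use one null set for all $f$. Note that any $e\in E$ fixed by the stabiliser $G_q$ is the value at $q$ of such a map: define it on the orbit of $q$, extend continuously, and average over $G$.

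For almost every $q$, each of its coordinates $s_l$ topologically generates a maximal torus. Fix such a $q$, and let $T$ be one of these tori; there is one, as $n\geq3$. If $(z,\alpha)\in G_q$, then $\alpha$ fixes each $s_l^{|Z|}$, and so fixes each of the tori pointwise. It follows that $z(x_l)=1$ for $l\neq i,j$, and that $\alpha$ is conjugation by an element of $T$. Thus
\[ G_q\leq Z_i\times Z_j\times T/Z. \]

The space $V_{i,\sigma}\cap V_{j,\tau}$ has a basis of weight vectors for $T$. Let $v$ be one of them, of weight $\beta$. Since $\tau$ is large, there is a non-zero $h\in\cE_\tau$ with $h(csc^{-1})=\beta(c)h(s)$ for all $c\in T$. The function
\[ e(s_i,s_j)=\chi_\sigma(s_i)\,h(s_j)\,v \]
is fixed by $Z_i\times Z_j\times T/Z$, so we may choose $f$ with value $e$ at $q$. Equation \eqref{twoways} becomes
\[ \chi_\sigma(s_i)\,h(s_j)\,\big(\Phi_{i,\sigma}(\rho|_{A_i})v-\Phi_{j,\tau}(\rho|_{A_j})v\big)=0. \]
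The analytic function $\chi_\sigma(s_i)h(s_j)$ is non-zero almost everywhere, and the lemma follows by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $S\colon H^0_V\to H^0_W$ commute with $\Gamma_0\leq\Gamma$, and extend it by zero on the orthogonal complement of $H^0_V$ in $H_V$.

Fix $i\neq j$ and a full $\sigma$. The space $V_{i,\sigma}$ is the sum of the spaces $V_{i,\sigma}\cap V_{j,\tau}$ with $\tau$ large. By Lemma~\ref{compare}, on each of these $\Phi_{i,\sigma}$ agrees with a function that does not involve $\rho(x_j)$. This holds for every $j\neq i$, so $\Phi_{i,\sigma}$ is almost everywhere constant.

Let $V_\omega$ be the eigenspace of $Z^n$ in $V$ for the character $\omega=(\omega_1,\dots,\omega_n)$. Consider the pairs $(i,\sigma)$ with $\sigma$ full and $\omega_\sigma=\omega_i$. Given two of them, $(i,\sigma)$ and $(i',\sigma')$, choose $j\notin\{i,i'\}$ and a large $\tau$ with $\omega_\tau=\omega_j$. Both $\Phi_{i,\sigma}$ and $\Phi_{i',\sigma'}$ agree with $\Phi_{j,\tau}$ on $V_\omega$. Hence all the $\Phi_{i,\sigma}$ are restrictions of a single linear map $\Phi\colon V\to W$, and $Sf=\Phi\circ f$ for every $1$-full $f\in H_V$.

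For such $f$, both $f$ and $\Phi\circ f$ are equivariant, so $f$ takes values in the kernel of $\Phi g-g\Phi$ for each $g\in G$. This kernel must then be $V$, so $\Phi$ is $G$-equivariant. The operator $f\mapsto Sf-\Phi\circ f$ on $H^0_V$ commutes with $\Gamma_0$ and vanishes on the $1$-full functions. By Theorem~\ref{spread}, it is zero.
\end{proof}

\textbf{The full automorphism group.} The group $\Aut(F_n)$ commutes with $\Aut(K)$, but permutes the characters of $Z^n$. Taking account of this gives our first theorem.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $K$ be simple and simply-connected. We treat all the groups $K/C$ with $C\leq Z$ at once. Each irreducible representation of $G$ occurs in $H^0=L^2_0(K^n)$ with infinite multiplicity, so $H^0$ is an infinite multiple of the regular representation of $G$. By Theorem~\ref{B}, the commutant of $\IA_n$ on $H^0$ is the von Neumann algebra generated by $G$. Let $\mathcal A$ be the von Neumann algebra generated by the open subgroup $\Aut(K)$, and let $p_\omega$ project onto the $\omega$-eigenspace of $Z^n$. Each member of the commutant then has a unique expression
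\[ \sum_\omega p_\omega a_\omega,\qquad a_\omega\in\mathcal A. \]
It commutes with $\Aut(F_n)$ exactly when $a_\omega$ depends only on the $\Aut(F_n)$-orbit of $\omega$.

The group $\Aut(F_n)$ acts on the tuples $\omega=(\omega_1,\dots,\omega_n)$ through $\mathrm{GL}(n,\mathbb Z)$. Every subgroup of the dual of $Z$ is generated by two elements. Since $n\geq3$, the Smith normal form shows that any two $n$-tuples generating the same subgroup lie in one orbit. The orbits are thus the level sets of $C(\omega):=\bigcap_i\ker\omega_i$.

Let $p_C$ be the sum of the $p_\omega$ with $C(\omega)=C$. The functions in $H^0$ pulled back from $(K/C)^n$ are those involving only characters with $C(\omega)\geq C$. Hence
\[ p_CH^0=L^2_{\new}((K/C)^n), \]
and the decomposition in the theorem follows. Each $\alpha\in\Aut(K)$ conjugates $p_C$ to $p_{\alpha(C)}$. Therefore the $\Aut(F_n)$-equivariant operators $p_CH^0\to p_{C'}H^0$ form the weakly closed span of those $\alpha$ with $\alpha(C)=C'$. Such $\alpha$ are precisely the isomorphisms $K/C\to K/C'$.

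Taking $C=C'$, we see that the commutant of $\Aut(F_n)$ on $p_CH^0$ is generated by $\Aut(K/C)$. As $p_CH^0$ is an infinite multiple of the regular representation of $\Aut(K/C)$, the spaces $\cH(K/C,U)$ are infinite-dimensional, irreducible and pairwise inequivalent. If $K/C\not\cong K/C'$, there are no non-zero intertwining operators between the corresponding spaces. Finally, there are none for two groups with non-isomorphic universal covers, by the last sentence of Theorem~\ref{multiplier} together with Theorem~\ref{spread}.
\end{proof}

\section{The stabiliser of a partial basis}
We now prove Theorems~\ref{multiplier} and~\ref{spread}.

\textbf{Separating families of representations.} Direct integrals of pairwise inequivalent irreducible representations of a free group need not be disjoint. They are disjoint when the representations are finite-dimensional. This is a case of the Stone--Weierstrass theorem of Kaplansky \cite{Kaplansky}, and we include the short argument.

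\begin{lemma}\label{disjoint}
Let $B$ and $B'$ be Borel subsets of compact metric spaces, with finite Borel measures. Let $(\Pi_b)_{b\in B}$ and $(\Pi'_{b'})_{b'\in B'}$ be continuous families of irreducible unitary representations of a countable group $\Delta$, on finite-dimensional spaces $E$ and $E'$. If no $\Pi_b$ is equivalent to any $\Pi'_{b'}$, then every $\Delta$-equivariant operator $L^2(B;E)\to L^2(B';E')$ is zero.
\end{lemma}
\begin{proof}
By inner regularity, we may assume that $B$ and $B'$ are compact. Let $\mathfrak A$ be the norm closure of the image of $\C\Delta$ in $C(B,\End E)\oplus C(B',\End E')$. An equivariant operator intertwines the two actions of $\mathfrak A$, so it suffices to show that $(1,0)\in\mathfrak A$.

Given $b$ and $b'$, the Jacobson density theorem provides $a\in\mathfrak A$ with value $1$ at $b$ and $0$ at $b'$. A suitable continuous function of $a^*a$ is positive, invertible near $b$, and zero near $b'$. Keeping $b'$ fixed, a finite sum of such elements is invertible on all of $B$ and zero near $b'$. Applying functional calculus again, we obtain an element equal to $1$ on $B$ and $0$ near $b'$. A finite product of these is $(1,0)$.
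\end{proof}

\begin{proof}[Proof of Theorem~\ref{multiplier}]
Let $G_i=\Hom(A_i,Z)\rtimes\Aut(K)$, so that $G=Z_i\rtimes G_i$. Let $Y^\circ$ be the Borel set of $y\in Y_i$ for which $y(\Lambda_i)$ is dense. It is $G_i$-invariant, and conull by Lemma~\ref{dense}. If $(z,\alpha)$ fixes $y\in Y^\circ$, then $\alpha$ fixes $y(\Lambda_i)$ pointwise, because $\Lambda_i\leq[A_i,A_i]$. Hence $G_i$ acts freely on $Y^\circ$.

As $G_i$ is compact, there is a Borel set $B\subset Y^\circ$ meeting each orbit once. We give it the quotient measure. Restricting equivariant functions to $B\times K$ yields a unitary isomorphism
\begin{equation}\label{model}
H_V\;\cong\;\bigoplus_\sigma L^2(B;\cE_\sigma)\otimes V_{i,\sigma}.
\end{equation}
There are infinitely many full $\sigma$ with each central character, so the remarks made after Theorem~\ref{spread} follow. By \eqref{twist}, the group $\Lambda_i\times\Lambda_i$ acts on the copy of $\cE_\sigma$ over $b\in B$ by left and right translation through $b$. This representation $\Pi_{b,\sigma}$ is irreducible, since $b(\Lambda_i)$ is dense.

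\textbf{Claim:} If $\sigma$ is full and $\Pi_{b,\sigma}\cong\Pi_{b',\sigma'}$, then $b=b'$ and $\sigma\cong\sigma'$.

Restricting to $1\times\Lambda_i$, we may identify the spaces of $\sigma$ and $\sigma'$ so that $\sigma\circ b=\sigma'\circ b'$ on $\Lambda_i$. Taking closures gives $\sigma(K)=\sigma'(K)$. Both $\sigma$ and $\sigma'$ are then universal covers of this group, so $\sigma=\sigma'\circ\alpha$ for some $\alpha\in\Aut(K)$. Thus $b'$ and $\alpha\circ b$ agree on $\Lambda_i$ modulo $Z$. Let $a\in A_i$. As $\Lambda_i$ is normal, $b'(a)^{-1}\alpha(b(a))$ centralises the dense image of $b'(\Lambda_i)$ in $K/Z$, and so lies in $Z$. Hence $b$ and $b'$ are in one $G_i$-orbit, and $b=b'$. Density of $b(\Lambda_i)$ now gives $\sigma\cong\sigma'$, proving the claim.

Let $\sigma$ be full. By the claim and Lemma~\ref{disjoint}, $S$ maps the $\sigma$-summand of $H_V$ into the $\sigma$-summand of $H_W$. Applying the lemma to a Borel subset of $B$ and its complement, we see that this restriction of $S$ commutes with $L^\infty(B)$. It is therefore given by a measurable family of linear maps $\cE_\sigma\otimes V_{i,\sigma}\to\cE_\sigma\otimes W_{i,\sigma}$, almost all of which intertwine $\Pi_{b,\sigma}$. By Schur's lemma, these have the form $1\otimes\Phi_{i,\sigma}(b)$. For $g=(z,\alpha)\in G_i$, set
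\[ \Phi_{i,\sigma}(gb)=g\,\Phi_{i,\sigma\circ\alpha}(b)\,g^{-1}. \]
The required formula holds on $B\times K$, and so almost everywhere by equivariance.

For the last statement, the closure of $\Pi_{b,\sigma}(1\times\Lambda_i)$ has the same Lie algebra as $K$ when $\sigma$ is full. No quotient of $K'$ has this Lie algebra, so Lemma~\ref{disjoint} applies again.
\end{proof}

\textbf{Making a function depend on $x_1$.} If a function depends on $\rho(x_j)$, then multiplying $x_j$ by a long random word makes it depend on $\rho(x_1)$ as well. We do this for each $j$ in turn.

\begin{proof}[Proof of Theorem~\ref{spread}]
We first show that for $j\neq1$, $h\in L^2(X;V)$ and $\delta>0$, there is $w\in\Lambda_j$ such that
\begin{equation}\label{small}
\big\|P_1^k\,\pi(R_j(w))\,(1-P_j^k)h\big\|<\delta\qquad\text{for all }k.
\end{equation}
We may assume that $h$ is continuous. Fix $k$, and put $u=(1-P_j^k)h$. For $y\in Y_j$, form $y'$ by replacing the $K_k$-component of $y(x_1)$ with an independent random element of $K_k$. The square of the norm in \eqref{small} is
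\[ \int\big\langle u(y',s\,y'(w)),\;u(y,s\,y(w))\big\rangle, \]
integrated over $y$, $y'$ and $s$. By Lemma~\ref{dense} with $a=x_1$, the homomorphism $(y,y'_k)\colon\Lambda_j\to K\times K_k$ almost surely has dense image. Now average over $w$, using \eqref{equi} and dominated convergence. In the limit, $y'_k(w)$ is uniformly distributed and independent of $y(w)$, so $u$ is replaced in the first slot by $P_j^ku=0$. The average of the sum over $k$ of the squared norms thus tends to zero, which gives \eqref{small}.

Put $h_1=f$. For $j=2,\dots,n$, put $h_j=\pi(R_j(w_j))h_{j-1}$, where $w_j$ satisfies \eqref{small} for $h=h_{j-1}$. Let $Q_j^k=P_1^kP_{j+1}^k\cdots P_n^k$. The operator $\pi(R_j(w_j))$ is a tensor product over the simple factors of $K$, and its $k$th tensor factor is the identity on the range of $P_j^k$. On that range it therefore commutes with $Q_j^k$, so
\[ \|Q_j^kh_j\|\;\leq\;\delta+\|Q_j^kP_j^kh_{j-1}\|\;=\;\delta+\|Q_{j-1}^kh_{j-1}\|. \]
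Since $f\in H^0_V$, we have $Q_1^kh_1=0$. Hence $\|P_1^kh_n\|\leq n\delta$ for every $k$, and $h_n$ is within $rn\delta$ of the $1$-full function $\prod_k(1-P_1^k)h_n$.

If $S$ is equivariant and kills the $1$-full functions, then $\|Sf\|=\|S\pi(\gamma)f\|\leq\epsilon\|S\|$ for every $\epsilon$, so $S=0$.
\end{proof}

\section{Normal subgroups}
Let $N$ be as in Theorem~\ref{C}. Ergodicity passes to quotients of $K$, so we continue to assume that $K$ is simply-connected. Write $A=A_n$ and $Y=Y_n$, and let $P=\prod_kP_n^k$ be the projection that averages over $\rho(x_n)$.

\begin{lemma}\label{move}
There is $\phi\in N$ such that, for every compact connected simple Lie group $L$, the function $\rho\mapsto t(\rho(\phi(x_1)))$ on $\Hom(F_n,L)$ depends on $\rho(x_n)$.
\end{lemma}
\begin{proof}
Suppose that $\phi\in\Aut(F_n)$ takes every primitive element to a conjugate of itself or its inverse. In the Cayley tree, $\phi(x_i)$ and $\phi(x_j)$ have translation length $1$ and their product has translation length $2$, so their axes meet. All $n$ axes therefore share a vertex, and after an inner automorphism we have $\phi(x_i)=x_i^{\pm1}$. The primitive elements $x_ix_j$ show that the signs agree, and $x_1x_2x_3$ shows that they are positive. Thus $\phi$ is inner.

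Hence some $\phi\in N$ takes a primitive element $a$ to an element not conjugate to $a^{\pm1}$. Conjugating $\phi$ in $\Aut(F_n)$, we arrange that $a=x_1$ and that the cyclic reduction $u$ of $\phi(x_1)$ involves $x_n$.

Choose a non-trivial homomorphism $\SU(2)\to L$. The pullback of $t$ is a non-constant polynomial in the trace. As $\SU(2)$ is Zariski dense in $\SL_2(\C)$, it suffices to show that $\tr\rho(u)$ depends on $\rho(x_n)$ for $\rho\in\Hom(F_n,\SL_2(\C))$. This is clear if $u$ is a power of $x_n$. Otherwise, we may write $u=x_n^{e_1}a_1\cdots x_n^{e_l}a_l$, with $e_j\neq0$ and $1\neq a_j\in A$. Take $\rho$ faithful on $A$, and let $\rho(x_n)=1+\lambda D$, where $D\neq0$ is nilpotent and its kernel is not preserved by any $\rho(a_j)$. The coefficient of $\lambda^l$ in $\tr\rho(u)$ is $\prod_je_j\tr(D\rho(a_j))\neq0$.
\end{proof}

Fix such a $\phi$. For $\rho\in X$, write $\rho=(y,s)$ and $\rho\circ\phi=(y',s')$, with $y,y'\in Y$.

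\begin{lemma}\label{limit}
The operator $P\pi(\phi)P$ lies in the weakly closed convex hull of $\pi(N)$.
\end{lemma}
\begin{proof}
Both $y$ and $y'$ are uniformly distributed. The $2r$ analytic functions $t(y_k(x_1))$ and $t(y'_k(x_1))$ are non-constant. Those with different $k$ involve independent variables, and the two with the same $k$ differ by Lemma~\ref{move}. So their values are distinct almost everywhere, and by Lemma~\ref{dense} the homomorphism $(y,y')\colon A\to K\times K$ almost surely has dense image.

For $w\in A$, the automorphism $\phi_w=R_n(w)^{-1}\phi R_n(w)$ lies in $N$. For continuous $f$ and $h$, we have
\[ \langle\pi(\phi_w)f,h\rangle=\int_Xf(y',s'y'(w))\,\overline{h(y,s\,y(w))}\,d\rho. \]
By \eqref{equi}, the averages over $w$ converge to $\langle\pi(\phi)Pf,Ph\rangle$. The averaged operators have norm at most one, so they converge weakly to $P\pi(\phi)P$.
\end{proof}

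\begin{proof}[Proof of Theorem~\ref{C}]
(1) By Lemma~\ref{limit}, an $N$-invariant function $f$ satisfies $f=P\pi(\phi)Pf$, and so does not depend on $\rho(x_n)$. Since $N$ is normal, permutations of the basis preserve the space of $N$-invariant functions. Such a function thus depends on no coordinate, and is constant.

(2) Let $K$ be simple and simply-connected, and let $H$ be the space of $G$-invariant functions in $L^2(X)$. We must show that $N$ is irreducible on the functions of mean zero in $H$. Let $M$ be the von Neumann algebra on $H$ generated by $\pi(N)$. It is normalised by $\Aut(F_n)$. We view $\Aut(A)$ as a subgroup of $\Aut(F_n)$ fixing $x_n$.

\emph{Step 1: $P\in M$.} The space $PH$ consists of the $G_n$-invariant functions on $Y$. As $A$ has rank at least three, Theorem~\ref{B} shows that $\Aut(A)$ is irreducible on the functions of mean zero in $PH$.

Suppose that $P\pi(\phi)P$ vanished on these functions. Then the images of $y$ and $y'$ in $Y/G_n$ would be independent, and the $(G_n\times G_n)$-invariant compact set
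\[ \{(y,gy')\mid\rho\in X,\ g\in G_n\} \]
would have full measure in $Y\times Y$. However, this set is a smooth image of a manifold of dimension $(n+1)\dim K$, which is less than $\dim(Y\times Y)=2(n-1)\dim K$ because $n\geq4$.

The range of $P\pi(\phi)P$ thus contains the constants and a non-zero function of mean zero. Hence the ranges of its $\Aut(A)$-conjugates span a dense subspace of $PH$. These conjugates lie in $M$ by Lemma~\ref{limit}, so $P\in M$.

\emph{Step 2: the closed span $E$ of $\pi(N)PH$ equals $H$.} The projection $e$ onto $E$ commutes with $N$, with $\Aut(A)$, and with $T_n(A\times A)$. It is the identity on $PH$. By Theorem~\ref{multiplier}, it multiplies each other component $f_{n,\sigma}$ by a function $\Phi_\sigma(y)\in\{0,1\}$; here $\sigma$ runs over the non-trivial irreducible representations of $K/Z$. Each $\Phi_\sigma$ is $\Aut(A)$-invariant, and so is constant by part (1) applied to $A$. Thus $E$ consists of the functions in $H$ whose components lie in some $\Aut(K)$-invariant set $\Sigma$ of representations.

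In particular, $e$ commutes with multiplication by the bounded members of $PH$, and so with multiplication by the bounded members of $\pi(N)PH$. These span a dense subspace of $E$. It follows that $E$ contains the product of any two of its bounded members.

The function $t(\rho(\phi(x_1)))$ lies in $E$, but not in $PH$, by Lemma~\ref{move}. So $\Sigma$ contains a non-trivial $\sigma$. Let $\chi$ be the character of the sum of the $\Aut(K)$-conjugates of $\sigma$. Then $E$ contains every polynomial in $\chi(\rho(x_n))$ and its complex conjugate. As $\chi$ is the character of a faithful representation of $K/Z$, each irreducible character of $K/Z$ occurs in such a polynomial. Therefore $\Sigma$ contains every irreducible representation of $K/Z$, and $E=H$.

\emph{Step 3: conclusion.} For $\gamma\in N$, let $P_\gamma=\pi(\gamma)P\pi(\gamma)^{-1}$, which lies in $M$. For $\theta\in T_n(A\times A)$, we have $P\pi(\theta)=P$, and so
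\[ P_\gamma\,\pi(\theta)=P_\gamma\,\pi(\gamma\theta^{-1}\gamma^{-1}\theta)\in M. \]
Let $S$ be an operator on $H$ commuting with $N$. Then $P_\gamma\big(\pi(\theta)S-S\pi(\theta)\big)=0$ for all $\gamma\in N$, so $S$ commutes with $\pi(\theta)$ by Step 2. Conjugating by permutations of the basis, we find that $S$ commutes with every $T_i(u,v)$, and hence with $\Gamma_0$. Apply this to the projection onto an $N$-invariant closed subspace of the functions of mean zero in $H$. By Theorem~\ref{B}, that subspace is zero or everything.
\end{proof}

\end{document}
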